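\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage[letterpaper,centering,text={6.5in,9in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\rmax}{\widetilde{\max}}

\begin{document}

\title{Stabilized ellipsoid embeddings within the volume bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide when the product of a four-dimensional ellipsoid with $\C$ embeds symplectically in the product of a second ellipsoid with $\C$, whenever the first ellipsoid has no more volume than the second. The only obstructions come from rigid rational curves with a single cusp. The same holds for convex toric domains and for rational surfaces. For irrational ruled manifolds, and for K\"ahler surfaces with $b_1>0$, we compute the stabilized embedding function with no condition on volume.
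\end{abstract}
\maketitle

\section{Introduction}

In this note we construct symplectic embeddings in dimension six and use them to solve a part of the stabilized ellipsoid embedding problem. This problem asks when $E(a_1,a_2)\times\C^N$ embeds in $E(b_1,b_2)\times\C^N$, see \cite[Problem 1.0.2]{ms2}. Guth \cite{gu} discovered that the four-dimensional volume is no longer an obstruction, and Hind and Kerman \cite{hk1} that certain holomorphic planes still are. When the target is a ball the problem was solved by McDuff and Siegel \cite{ms2}, following \cite{hi}, \cite{cgh}, \cite{cghm} and \cite{mc3}. For other ellipsoids the answer is known for special parameters, see \cite{cghs}. Rational curves with a cusp are expected to give all the obstructions, see \cite{ms2} and \cite{uni}, but matching embeddings have been scarce. The sharp embeddings in these papers are either products or come from folding. We give a different construction. It works for every target ellipsoid, and it shows which four-dimensional obstructions beyond the volume survive stabilization.

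\subsection{The Setting}
We write
$$E(a_1,a_2)=\left\{\frac{\pi|z_1|^2}{a_1}+\frac{\pi|z_2|^2}{a_2}\le 1\right\}\subset\C^2 .$$
All embeddings, denoted by $\hookrightarrow$, are symplectic. For a symplectic four-manifold $X$ and $a\ge1$, the stabilized embedding function is
$$c_X(a)=\inf\{\mu>0 \mid E(1,a)\times\C\hookrightarrow \mu X\times\C\},$$
where $\mu X$ is $X$ with its form multiplied by $\mu$.

Our targets have the form $X=M\smallsetminus D$, with $(M,\omega)$ closed, and are of three types. Here and below, \emph{ruled} includes blow-ups.
\begin{enumerate}
\item[(a)] $M$ is rational or ruled, and $D$ is empty.
\item[(b)] $X$ is the interior of a convex toric domain whose moment image is a Delzant polygon, $M$ is the toric manifold of this polygon, and $D$ is the union of the toric divisors over the edges not contained in the axes.
\item[(c)] $M$ is a projective surface which is not ruled, $\omega$ is a K\"ahler form whose class is a real combination of algebraic classes, and $D$ is empty.
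\end{enumerate}

The \emph{weights} $w_1,w_2,\dots$ of a pair $(p,q)$ of positive integers are the side lengths of the squares obtained by repeatedly cutting a largest possible square from a $p\times q$ rectangle. They satisfy
\begin{equation}\label{weights}
\sum w_i^2=pq,\qquad \sum w_i=p+q-\gcd(p,q).
\end{equation}
Following \cite{ms1}, a triple $(A,p,q)$, with $A\in H_2(M;\Z)$ and $p,q$ coprime, is \emph{perfect} if $A-\sum w_ie_i$ is the class of a symplectic exceptional sphere in a small blow-up of $M$ with exceptional classes $e_i$. Then $A^2=pq-1$ and $c_1(A)=p+q$. These are the classes of rigid rational curves whose only singularity is a $(p,q)$ cusp. We set
$$u_M(a)=\sup_{(A,p,q)\text{ perfect}}\frac{\min(p,qa)}{\omega(A)},\qquad v_M(a)=\sqrt{\frac{a}{[\omega]^2}},$$
where the supremum of the empty set is zero. The second function is the volume bound of the four-dimensional problem.

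\subsection{The Results}

\begin{question}\label{q}
What prevents $E(1,a)\times\C$ from embedding in $\mu X\times\C$?
\end{question}

\noindent{\bf Answer 1.} {\it Perfect triples do.} This is due to McDuff and Siegel. The case $p=q=1$ is Gromov's nonsqueezing theorem.

\begin{theorem}[{\cite[Theorems A, D and G]{ms1}}]\label{lower}
For every closed symplectic four-manifold $M$ we have $c_M\ge u_M$.
\end{theorem}

\noindent{\bf Answer 2.} {\it Within the volume bound, nothing else does.} Our main result is the following.

\begin{theorem}\label{main}
Let $X=M\smallsetminus D$ be of type (a), (b) or (c). For all $a\ge1$,
$$u_M(a)\le c_X(a)\le\max\{u_M(a),v_M(a)\}.$$
In particular, $c_X(a)=u_M(a)$ whenever $c_X(a)>v_M(a)$ or $u_M(a)\ge v_M(a)$.
\end{theorem}

Every convex toric domain is a limit of domains of type (b), and $c_X$ is continuous under such limits by scaling. For ellipsoids the criterion reads as follows.

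\begin{corollary}\label{ell}
Let $b>1$ be rational, and let $b_1,\dots,b_n$ be the side lengths of the squares cut as above from a $b\times(b-1)$ rectangle. Suppose that $\mu\ge\sqrt{a/b}$. Then $c_{E(1,b)}(a)\le\mu$ if and only if
$$\mu\Big(db-\sum m_ib_i\Big)\ge\min(p,qa)$$
for every perfect triple $(dH-\sum m_iE_i,\,p,\,q)$ in the $n$-fold blow-up of $\CP^2$.
\end{corollary}

Few pairs $(p,q)$ can matter. If $b^+(M)=1$ then $\omega(A)^2\ge[\omega]^2A^2$, so a perfect triple exceeds the volume bound only if
\begin{equation}\label{few}
\min(p,qa)^2>a(pq-1).
\end{equation}
For an integer $a$, and $p\ge q$, this forces $q=1$ and $p\in\{1,a-1,a\}$.

As an example, let $b\ge4$ be even and $a=b+4$. The polygon of $E(1,b)$ is a limit of trapezoids whose toric manifolds are $S^2\times S^2$, with areas tending to $1$ and $b/2$. Since squares are even there, $p$ is odd. The ratios given by $p=1$ and $p=b+3$ are at most $1$ and $(b+3)/(b+1)$, and both are less than the volume bound. Hence
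$$c_{E(1,b)}(b+4)\le\sqrt{1+4/b}.$$
This is smaller than the optimal four-dimensional constant $1+\frac{2(b+1)}{b(b+2)}$ of \cite{cgfs}, and smaller than the folding bound $\frac{2b+8}{2b+3}$ of \cite{cghs}.

\medskip
\noindent{\bf Answer 3.} {\it For many manifolds with $b_1>0$, the volume bound can be dropped.}

\begin{theorem}\label{irregular}
Let $a\ge1$.
\begin{enumerate}
\item[(i)] If $M$ is a symplectic four-manifold ruled over a surface of positive genus, with fibres of area $f$, then $c_M(a)=1/f$.
\item[(ii)] If $M$ is a closed K\"ahler surface with $b_1>0$ which is not ruled, then $c_M(a)=0$.
\end{enumerate}
\end{theorem}

In both cases $c_M=u_M$, so rational curves give all the obstructions. Part (ii) follows from a statement valid in every dimension, Proposition \ref{albanese}.

Two things are not proved here. When the domain has more volume than the target ellipsoid, the problem remains open outside the cases cited above. Also, our embeddings give embeddings for every $N\ge1$ by taking products, but for $N\ge2$ the obstruction of Theorem \ref{lower} is established in \cite{ms1} only if $M\times\C^N$ is semipositive.

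\medskip
One step in the proof of Theorem \ref{main} resembles an argument of Hind and Kerman in \cite{hk2}. They begin with a degenerate configuration supplied by an invariance theorem, pass to the simple curves underlying its components, and use the nonnegative index of these curves to control their ends on the ellipsoid. Their goal is a curve that obstructs stabilized embeddings. We apply an index count to a curve supplied by Taubes' theorem and use the outcome to construct embeddings. The index shows that each end of a component, taken alone, has small action. In dimension four the sum of these actions may still obstruct. However, the ends can be separated in a covering space, and the extra factor $\C$ allows us to descend from the cover.

Several ingredients are borrowed. The descent, Lemma \ref{cover}, is a form of Polterovich's embedding of large balls in $T^2\times\R^2$, which is explained in \cite{gu}. The use of Taubes' curves to build embeddings goes back to McDuff \cite{mc2} and Biran \cite{bi}. Ellipsoids were obtained from singular divisors by Opshtein \cite{op}, and from weighted Seshadri constants by Evans \cite{ev}. We glue potentials in the manner of Demailly and P\u{a}un \cite{dp}.

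\subsection{Structure}
Section \ref{proof} contains the proofs of Theorem \ref{main} and Corollary \ref{ell}. Theorem \ref{irregular} is proved in Section \ref{beyond}.

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{The Plan}
The lower bound is Theorem \ref{lower}, since $X\subset M$. For the upper bound, fix positive integers $a_1,a_2$. Suppose that an almost complex structure $J$ is integrable near a point $o$, with holomorphic coordinates $(z_1,z_2)$ centred there. For a holomorphic germ $f=\sum c_{ij}z_1^iz_2^j$ put
$$\nu(f)=\min\{i/a_1+j/a_2\mid c_{ij}\ne0\}.$$
If $\gamma$ is a branch of a curve at $o$, on which $z_1$ and $z_2$ vanish to orders $m$ and $n$, put
$$\A(\gamma)=\min(ma_1,na_2).$$
A branch plays the role of a negative end on $\partial E(a_1,a_2)$, and $\A(\gamma)$ that of its action. The function $\tau=\log(|z_1|^{2a_1}+|z_2|^{2a_2})$ satisfies
\begin{equation}\label{tau}
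\log|f|^2\le\nu(f)\,\tau+O(1),\qquad \tau(\gamma(t))=\A(\gamma)\log|t|^2+O(1)
\end{equation}
near $o$, where $t$ is a parameter on the normalization of $\gamma$.

\begin{definition}
Let $\rho>1$. A \emph{$\rho$-configuration} consists of
\begin{itemize}
\item an $\omega$-tame $J$, and a compact reduced $J$-holomorphic curve $S\supset D$ with irreducible components $S_j$, such that $J$ is integrable near $S$;
\item a point $o\in S\smallsetminus D$ with holomorphic coordinates;
\item numbers $x_j>0$ and a closed form $\omega_0$ taming $J$, with $[\omega]=[\omega_0]+\sum x_j\PD[S_j]$.
\end{itemize}
We require $\omega$ and $\omega_0$ to be of type $(1,1)$ near $o$ and near the nodes of $D$. We also require:
\begin{enumerate}
\item[(C1)] $\sum x_j\nu(f_j)\ge\rho$, where $f_j$ is a local equation of $S_j$ at $o$.
\item[(C2)] If $S_j$ is rational and $\gamma$ is a branch of $S_j$ at $o$, then $\rho\A(\gamma)<\omega(S_j)$.
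\end{enumerate}
\end{definition}

Note that (C2) concerns one branch at a time. The upper bound reduces to the next two statements.

\begin{proposition}\label{I}
Suppose that $\rho^2a_1a_2<[\omega]^2$, and that $\rho\min(pa_1,qa_2)<\omega(A)$ for every perfect triple $(A,p,q)$. Then a $\rho$-configuration exists.
\end{proposition}

\begin{proposition}\label{II}
If a $\rho$-configuration exists, then $E(a_1,a_2)\times\C\hookrightarrow X\times\C$.
\end{proposition}

Indeed, let $\mu>\max\{u_M(a),v_M(a)\}$. For $\rho$ close to $1$ and rational $a_1,a_2$ slightly larger than $1/\mu$ and $a/\mu$, the inequalities of Proposition \ref{I} hold. Rescaling $\omega$ and the $a_i$ together makes the $a_i$ integers. The two propositions then give $c_X(a)\le\mu$.

\subsection{The index of a branch}\label{index}
Let $X$ be of type (a) or (b). Choose a Darboux ball centred at a point $o\notin D$. We consider tame $J$ which are standard on this ball and equal to the toric complex structure on a fixed closed neighbourhood of $D$, disjoint from the ball.

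For generic such $J$, the simple rational curves in a class $A$ with a marked point at $o$, where $z_1$ and $z_2$ vanish to orders at least $m$ and $n$, form a manifold of dimension
\begin{equation}\label{ind}
2\,(c_1(A)-m-n).
\end{equation}
See \cite[Section 6]{cm} and \cite[Section 3]{ms1}. This applies because a closed curve through $o$ must enter the region where $J$ is free to vary. Fix a $J$ which is generic in this sense for all $A,m,n$.

\begin{lemma}\label{branch}
Let $C$ be a simple rational $J$-holomorphic curve in class $A$, and let $\gamma$ be a branch of $C$ at $o$ with orders $m,n$. Then either $A^2\ge mn$, or $(A,m,n)$ is perfect.
\end{lemma}

\begin{proof}
The index \eqref{ind} is nonnegative. So $m$ and $n$ are finite and $c_1(A)\ge m+n$. Blow up $o$ and then the successive points on the proper transform of $\gamma$. If $m>n$, one blow-up replaces the orders $(m,n)$ by $(m-n,n)$. Hence the first multiplicities of $\gamma$ are the weights $w_i$ of $(m,n)$. By \eqref{weights}, the total $\delta$-invariant of $C$ satisfies
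$$2\delta(C)\ge\sum w_i(w_i-1)=mn-m-n+\gcd(m,n).$$
The adjunction formula now gives
$$A^2=c_1(A)-2+2\delta(C)\ge mn+\gcd(m,n)-2 .$$
If $A^2<mn$, then $\gcd(m,n)=1$ and every inequality above is an equality. In that case $\gamma$ is the only branch at $o$, and the proper transform of $C$ is an embedded sphere in the class $A-\sum w_ie_i$, of square $-1$. It is symplectic for a small blow-up form.
\end{proof}

\subsection{Proof of Proposition \ref{I}}
We use the following consequence of Taubes' theorem \cite{ta}, the wall crossing formula and Gromov compactness.

\begin{theorem}[{\cite[Lemma 2.2]{mc2}, \cite{ll}}]\label{taubes}
Let $(M,\omega)$ be rational or ruled, and let $B\in H_2(M;\Q)$ be Poincar\'e dual to a symplectic form deformation equivalent to $\omega$. Let $h$ be a sufficiently large and divisible integer. For every $\omega$-tame $J$, and any set of at most $\frac12(h^2B^2+hc_1(B))$ points, there is a $J$-holomorphic curve $\sum m_jS_j$ in the class $hB$ through these points. Here the $S_j$ are simple and the $m_j$ are positive integers.
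\end{theorem}

First let $X$ be of type (a) or (b), with $o$ and $J$ as in Section \ref{index}. Choose $\kappa>0$ so that $(1-\kappa)^2[\omega]^2>\rho^2a_1a_2$. Then choose a rational class $B$ close to $(1-\kappa)\PD[\omega]$, and a small $\epsilon>0$. The class
$$[\omega]-\PD(B)-\epsilon\PD[D]$$
is represented by a closed form $\omega_0$ which is close to $\kappa\omega$, and equals $\kappa\omega$ near $o$ and near the nodes of $D$. We may assume that $\omega_0$ tames $J$ and that $B^2>\rho^2a_1a_2$.

\medskip
\noindent{\bf Step 1.} \emph{A curve with a deep singularity.} Let $V_h$ be the span of the monomials $z_1^iz_2^j$ with $i/a_1+j/a_2<\rho h$. Its dimension is $\frac12\rho^2a_1a_2h^2+O(h)$. Fix $h$ as in Theorem \ref{taubes}, so large that $\dim V_h$ is at most the number of points allowed there. Choose a set $\Xi\subset\C^2$ of $\dim V_h$ points on which no nonzero element of $V_h$ vanishes.

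For small $t>0$ there is a curve in the class $hB$ through the points $(t^{1/a_1}\xi_1,t^{1/a_2}\xi_2)$, $\xi\in\Xi$. Along a sequence $t\to0$ these curves converge to a curve $\sum m_jS_j$ in the same class. Since $J$ is integrable near $o$, suitably normalized local equations $f_t$ converge uniformly near $o$ to a local equation $f$ of the limit.

We claim that $\nu(f)\ge\rho h$. Otherwise, expand $f_t(t^{1/a_1}\xi_1,t^{1/a_2}\xi_2)$ in powers of $\xi$. Its component in $V_h$ has norm at least a constant times $t^{\nu(f)}$. By the Cauchy estimates, the remainder is $O(t^{\rho h})$ on compact sets. Dividing by that norm and passing to a subsequence, we obtain a nonzero element of $V_h$ vanishing on $\Xi$. This is a contradiction.

Let $S$ be the union of $D$ and the $S_j$. Define the coefficients $x_j$ by
$$\sum x_jS_j=\frac1h\sum m_jS_j+\epsilon D.$$
They are positive, the class $[\omega]$ has the required decomposition, and (C1) holds.

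\medskip
\noindent{\bf Step 2.} \emph{The actions of the branches.} Let $\gamma$ be a branch at $o$ of a rational component in class $A$, with orders $m,n$. If $(A,m,n)$ is perfect, then (C2) is part of the hypothesis. Otherwise $A^2\ge mn$ by Lemma \ref{branch}. As $b^+(M)=1$, the light cone inequality gives
$$\omega(A)^2\ge[\omega]^2A^2>\rho^2a_1a_2\,mn\ge\rho^2\A(\gamma)^2 .$$

\medskip
\noindent{\bf Step 3.} \emph{Integrability.} So far $J$ is integrable near $o$ and $D$, and we make no changes there. Near the other singular points of $S$, a $C^1$-small perturbation turns $S$ into a curve with transverse double points which is holomorphic for a $C^0$-close structure \cite{mc1}. We still call these $S$ and $J$. The classes and genera of the components are unchanged.

Near each new double point, use the standard complex structure of a chart in which the two sheets are the axes and $J$ is standard at the origin. Along the rest of $S$, identify a tubular neighbourhood with a neighbourhood of the zero section in a holomorphic line bundle. We can take the identification to have complex linear derivative along $S$, and to be biholomorphic near the ends where an integrable structure is already fixed. On a thin enough neighbourhood of $S$, the resulting integrable structure is as close to $J$ as we wish. Interpolating with $J$ outside this neighbourhood gives a structure tamed by both $\omega$ and $\omega_0$. This completes the proof for types (a) and (b).

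\medskip
For type (c), let $J$ be the complex structure of $M$. Since $M$ is not ruled, we can choose $o$ on no rational curve, and then (C2) is vacuous. Take $B$ to be an ample rational class near $(1-\kappa)\PD[\omega]$, and $\omega_0$ a K\"ahler form in the remaining class. By Riemann--Roch, for large $h$ the bundle of $hB$ has more than $\dim V_h$ independent sections. Some nonzero section therefore has $\nu\ge\rho h$ at $o$, and its divisor gives the configuration. \qed

\subsection{Three lemmas}
The first lemma is the only place where the factor $\C$ is used. Closed one-forms $\alpha_1,\dots,\alpha_r$ with integer periods on a manifold $Y$ determine a principal $\Z^r$-bundle $\widetilde Y\to Y$, which may be disconnected.

\begin{lemma}\label{cover}
Suppose that $Y$ is symplectic and that the vector field dual to each $\alpha_i$ is complete. Then $\widetilde Y\times\C\hookrightarrow Y\times\C$.
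\end{lemma}

\begin{proof}
Complete vector fields lift to complete vector fields, so by induction we may assume that $r=1$. On $\widetilde Y$ the form $\alpha_1$ has a primitive $H$ which increases by $1$ under the generating deck transformation. The Hamiltonian flow $\phi^t$ of $H$ is complete. With a suitable orientation of the $(u,v)$-plane, the time one map of the function $vH$ on $\widetilde Y\times\R^2$ is
$$(y,u,v)\mapsto(\phi^v(y),\,u+H(y),\,v).$$
Restrict this map to $\{0<u<1\}$ and project to $Y\times\R^2$. Suppose that $(y,u,v)$ and $(y',u',v')$ have the same image. Then $v=v'$, and $\phi^v(y')$ is obtained from $\phi^v(y)$ by the deck transformation corresponding to some $m\in\Z$. Since $\phi^v$ preserves $H$, we have $u-u'=H(y')-H(y)=m$. Hence $m=0$ and the two points agree. Finally, the strip $(0,1)\times\R$ is symplectomorphic to $\C$.
\end{proof}

We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Given a real two-form $\theta$ on a complex surface, call a smooth function $\psi$ \emph{positive} if $\theta+dd^c\psi$ tames the complex structure. We write $\rmax$ for a regularized maximum, chosen to equal the maximum when its two arguments differ by at least $1$. The regularized maximum of positive functions is positive.

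\begin{lemma}\label{potential}
Let $S$ be a compact reduced curve in a complex surface, and let $P\subset S$ be a finite set containing its singular points. Let $g$ be a positive function on a punctured neighbourhood of $P$. Assume that on each branch $\gamma$ at a point of $P$ we have $g=\ell_\gamma\log|t|^2+O(1)$, and that each component $C$ of $S$ satisfies
$$\sum_{\gamma\subset C}\ell_\gamma<\int_C\theta .$$
Then there is a neighbourhood $W$ of $S$ and a positive function $\psi$ on $W\smallsetminus P$ such that $\psi-g$ is constant near each point of $P$.
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ so that the inequalities still hold with $\ell_\gamma+\epsilon$ in place of $\ell_\gamma$. On the normalization of each component we can then solve
$$\theta+dd^c\psi_0=\sigma+\sum(\ell_\gamma+\epsilon)\delta_\gamma,$$
where $\sigma$ is an area form of the appropriate total area and $\delta_\gamma$ is the point mass at the centre of $\gamma$. Thus $g-\psi_0\to+\infty$ along each branch.

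Fix small balls $B_p$ about the points $p\in P$, and a constant $c$ with $g-c<\psi_0-2$ on $S\cap\partial B_p$. There are smaller balls $B'_p$ with $g-c>\psi_0+2$ on $S\cap\partial B'_p$. Outside still smaller balls, $S$ is smooth. There we extend $\psi_0$ off $S$ and add a large multiple of the squared distance to $S$. The result, $\psi_1$, is positive along $S$ and hence near $S$.

Let $\psi$ be $g-c$ on the $B'_p$, $\rmax(g-c,\psi_1)$ on the $B_p\smallsetminus B'_p$, and $\psi_1$ elsewhere. These definitions fit together on the union of the $B'_p$ with a sufficiently thin neighbourhood of $S$.
\end{proof}

The last lemma is a standard relative form of Moser's theorem.

\begin{lemma}\label{moser}
Let $\sigma_0$ and $\sigma_1$ be closed forms taming $J$, with $\sigma_1-\sigma_0=d\beta$ for a compactly supported $\beta$. Let $D$ be a compact nodal $J$-holomorphic curve, and suppose that $\sigma_0=\sigma_1$ near its nodes. Then a compactly supported diffeomorphism preserving $D$ pulls $\sigma_1$ back to $\sigma_0$.
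\end{lemma}

\begin{proof}
The forms $\sigma_s=\sigma_0+s\,d\beta$ are symplectic, and $D$ is symplectic for each of them. After subtracting an exact form we may assume that $\beta$ vanishes near the nodes. Choose functions $F_s$, vanishing on $D$ and near the nodes, so that $\beta+dF_s$ vanishes on the $\sigma_s$-normal bundle of $D$. The Moser vector field of $\beta+dF_s$ is then tangent to $D$.
\end{proof}

\subsection{Proof of Proposition \ref{II}}
We build two forms on a finite cover of a neighbourhood of $S$. One is lifted from $M$, the other contains the ellipsoid, and they are isomorphic.

\medskip
\noindent{\bf Step 1.} \emph{Separating the branches.} In each branch of $S$ at $o$ choose a small circle around $o$. In each component through $o$ whose normalization has positive genus, choose also an embedded circle which does not separate the normalization. Take all these circles to be disjoint from each other and from the singular points of $S$. In particular they miss $D$.

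By the symplectic neighbourhood theorem for $\omega_0$, each circle has a neighbourhood which is a symplectic product $S^1\times(-\epsilon,\epsilon)\times\Delta$. Here $\Delta$ is a disc and $S$ corresponds to its centre. These neighbourhoods may be taken disjoint from each other and from $D$. Choose an open neighbourhood $U$ of $S$ on which $J$ is integrable, and which meets each of these products in $S^1\times(-\epsilon,\epsilon)\times\Delta'$ for a smaller concentric open disc $\Delta'$.

Let $x$ be the coordinate on $(-\epsilon,\epsilon)$, and let $\chi$ be a bump function of integral $1$. Each circle yields a closed one-form $\chi(x)dx$ on $U$, extended by zero, with integer periods. Call these forms $\alpha_1,\dots,\alpha_r$. Their $\omega_0$-dual vector fields rotate the factor $S^1$. Consequently:
\begin{enumerate}
\item[($*$)] For any symplectic form on $U$ which equals $\omega_0$ outside a compact set, the vector fields dual to the $\alpha_i$ are complete on $U\smallsetminus D$.
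\end{enumerate}
Indeed, they vanish near $D$, and near the rest of the frontier of $U$ they preserve the circles $S^1\times\{\mathrm{pt}\}$.

Let $\widetilde U\to U$ be the $\Z^r$-cover defined by the $\alpha_i$, and let $\widehat U=\widetilde U/(k\Z)^r$ for an integer $k\ge2$. Write $\widehat S$ and $\widehat D$ for the preimages of $S$ and $D$, and fix a preimage $\hat o$ of $o$. We claim that, for large $k$, each component $\widehat C$ of $\widehat S$ satisfies
\begin{equation}\label{room}
\rho\sum_{\gamma}\A(\gamma)<\int_{\widehat C}\omega,
\end{equation}
where the sum runs over the branches of $\widehat C$ at $\hat o$.

This is clear if $\hat o\notin\widehat C$. Otherwise let $C$ be the image of $\widehat C$. If $C$ is rational, then $\widehat C$ is the image of a lift of its normalization. A path in this normalization joining the centres of two different branches at $o$ maps to a loop in $U$. The form associated with the first branch has period $\pm1$ on this loop, so the loop does not close up in $\widehat U$. Hence $\widehat C$ has just one branch at $\hat o$, and \eqref{room} is (C2). If the normalization of $C$ has positive genus, it contains a loop on which one of the $\alpha_i$ has period $1$. Then $\widehat C$ covers $C$ with degree at least $k$, while the left side of \eqref{room} is bounded independently of $k$. This proves the claim.

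\medskip
\noindent{\bf Step 2.} \emph{A form on $M$.} Let $s_j$ be the canonical section of the line bundle $\mathcal O(S_j)$ over $U$. Choose metrics with $|s_j|=1$ outside a compact subset of $U$, and let $\Theta_j$ be their curvature forms. Put
$$\theta=\omega_0+\sum x_j\Theta_j,\qquad \varphi=\sum x_j\log|s_j|^2 .$$
Then $\theta$ is a closed form on $M$ in the class $[\omega]$. From now on, positivity refers to $\theta$ or to its lift. Off $S$ we have $\theta+dd^c\varphi=\omega_0$, so $\varphi$ is positive there. It tends to $-\infty$ along $S$.

Apply Lemma \ref{potential} to $S$, with $P$ its singular set and all $\ell_\gamma=0$. Near the nodes of $D$ choose $g$ smooth with $\theta+dd^cg=\omega$, which is possible since both forms have type $(1,1)$ there. Near the other points of $P$ let $g$ be a large multiple of $|z|^2$ in local coordinates. The lemma applies since $\int_{S_j}\theta=\omega(S_j)>0$, and it gives a smooth positive function $\psi$ near $S$.

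For large $K$ we have $\psi-K<\varphi-1$ near the boundary of a fixed compact neighbourhood of $S$. Hence
$$\Phi_1=\rmax(\varphi,\psi-K),$$
extended by $\varphi$, is smooth and positive on $U$. The form $\omega_1=\theta+dd^c\Phi_1$ extends by $\omega_0$ to all of $M$. It tames $J$, is cohomologous to $\omega$, and equals $\omega$ near the nodes of $D$. By Lemma \ref{moser},
\begin{equation}\label{same}
(M\smallsetminus D,\omega_1)\cong(X,\omega).
\end{equation}

\medskip
\noindent{\bf Step 3.} \emph{A form on the cover.} We use the same letters for the lifts of $\theta$, $\varphi$, $\Phi_1$ and $\omega_1$ to $\widehat U$. Near $\hat o$ write $\theta=dd^c\eta$. Apply Lemma \ref{potential} to $\widehat S$, with $P$ the union of its singular set and $\hat o$. Near $\hat o$ take
$$g=\rho\tau+|z|^2-\eta,$$
and near the other points of $P$ take the lifts of the functions used in Step 2. By \eqref{tau} we have $\ell_\gamma=\rho\A(\gamma)$ at $\hat o$. So the hypothesis of the lemma is \eqref{room}.

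Let $\hat\psi$ be the resulting function. As before, for large $K$ the function $\Phi=\rmax(\varphi,\hat\psi-K)$ is smooth and positive on $\widehat U\smallsetminus\{\hat o\}$, and equals $\varphi$ outside a compact set. By (C1) and \eqref{tau}, both $\varphi$ and $\hat\psi$ are at most $\rho\tau+O(1)$ near $\hat o$. Therefore
\begin{equation}\label{pole}
\Phi\le\rho\tau+O(1)\quad\text{near }\hat o .
\end{equation}

We now replace this pole by an ellipsoid. Fix $\rho'$ with $1<\rho'<\rho$, and a small coordinate ball $B$ about $\hat o$ which misses $\widehat D$. For $0<t\le1$, consider the smooth strictly plurisubharmonic function
$$G_t=\rho'\log\big(t+|z_1|^{2a_1}+|z_2|^{2a_2}\big)+|z|^2-c .$$
Choose $c$ so that $G_1-\eta<\Phi-1$ near $\partial B$. Define $\Phi_2$ to be $\rmax(\Phi,G_t-\eta)$ on $B$ and $\Phi$ elsewhere. We have $G_t\ge\rho'\tau-c$ and $\tau\to-\infty$ at $\hat o$. So by \eqref{pole} there is an $\epsilon'>0$, independent of $t$, such that $\Phi_2=G_t-\eta$ on
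$$B'=\{|z_1|^{2a_1}+|z_2|^{2a_2}\le\epsilon'\}\subset B.$$
Thus $\Phi_2$ is smooth and positive on $\widehat U$.

On $B'$ the form $\omega_2=\theta+dd^c\Phi_2$ equals $dd^cG_t$. This form is invariant under the standard torus action, with moment map
$$y_i=\frac{\rho'a_i|z_i|^{2a_i}}{t+|z_1|^{2a_1}+|z_2|^{2a_2}}+|z_i|^2,\qquad i=1,2.$$
It follows that the interior of $B'$ is equivariantly symplectomorphic to the toric domain over its moment image. This image is relatively open in the quadrant and contains the origin. On $\partial B'$ we have
$$\frac{y_1}{a_1}+\frac{y_2}{a_2}\ge\frac{\rho'\epsilon'}{t+\epsilon'},$$
which exceeds $1$ for small $t$. For such $t$ the image contains the triangle $y_1/a_1+y_2/a_2\le1$. Hence
$$E(a_1,a_2)\hookrightarrow(\widehat U\smallsetminus\widehat D,\omega_2).$$

\medskip
\noindent{\bf Step 4.} \emph{Descent.} The function $\Phi_2-\Phi_1$ has compact support in $\widehat U$, and $\omega_1=\omega_2$ near the nodes of $\widehat D$. By Lemma \ref{moser}, the ellipsoid also embeds in $(\widehat U\smallsetminus\widehat D,\omega_1)$. As it is simply connected, this embedding lifts to the preimage of $U\smallsetminus D$ in $\widetilde U$. By ($*$), Lemma \ref{cover} applies to $(U\smallsetminus D,\omega_1)$, and we obtain
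$$E(a_1,a_2)\times\C\hookrightarrow(U\smallsetminus D,\omega_1)\times\C .$$
Together with \eqref{same}, this proves Proposition \ref{II} and with it Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{ell}}
The moment triangle of $E(1,b)$ is obtained from that of $E(b,b)$ by $n$ successive corner cuts, of sizes $b_1,\dots,b_n$. Perturbing the sizes gives Delzant polygons which converge to the triangle, see \cite{cg}. Their toric manifolds $M_\epsilon$ are $n$-fold blow-ups of $\CP^2$, all with the same perfect triples. Their classes $[\omega_\epsilon]$ converge to the class $w$ dual to $bH-\sum b_iE_i$, which has square $b$.

Fix $\kappa>0$. For small $\epsilon$, both $(1+\kappa)w-[\omega_\epsilon]$ and $[\omega_\epsilon]-(1-\kappa)w$ lie in the forward cone. A perfect class has $A^2\ge0$ and positive area, so it pairs nonnegatively with both. Hence $\omega_\epsilon(A)/w(A)\to1$, uniformly over all perfect classes. The inequalities of Theorem \ref{main} therefore pass to the limit, and the corollary follows. \qed

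\section{Beyond the Volume Bound}\label{beyond}

In Section \ref{proof} the covers were defined only near a curve. When $b_1(M)>0$ we can also take covers of $M$ itself, and these have as much volume as we need. Since $M$ is compact, the completeness hypothesis of Lemma \ref{cover} is automatic.

\subsection{Ruled manifolds}
Let $M$ be as in Theorem \ref{irregular}(i). The classes of spheres lie in the span of the fibre class $F$ and the exceptional classes, where the intersection form is negative semidefinite. A perfect triple has $A^2=pq-1$, so it is $(F,1,1)$. Thus $u_M=1/f$, and $c_M\ge1/f$ by Theorem \ref{lower}.

Let $\widetilde M\to M$ be a connected infinite cyclic cover, and let $M_k=\widetilde M/k\Z$. The manifold $M_k$ is again ruled over a surface of positive genus, with fibres of area $f$, and $v_{M_k}=v_M/\sqrt k$. Given $a$ and $\mu>1/f$, Theorem \ref{main} yields an embedding $E(1,a)\times\C\hookrightarrow\mu M_k\times\C$ for large $k$. The domain is simply connected, so the embedding lifts to $\mu\widetilde M\times\C$. Lemma \ref{cover} now gives $c_M(a)\le\mu$. This proves part (i).

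\subsection{The Albanese map}
The next result holds in all dimensions. Its proof concentrates a K\"ahler form near a point, as McDuff and Polterovich do in \cite{mp}. The related growth of Seshadri constants in abelian covers is studied in \cite{dl}.

\begin{proposition}\label{albanese}
Let $(M,\omega)$ be a closed K\"ahler manifold. Let $F$ be a component of a general fibre of its Albanese map, of complex codimension $d$. Then for every ball $B\subset\C^d$,
$$(F,\omega|_F)\times B\times\C\hookrightarrow M\times\C .$$
\end{proposition}

\begin{proof}
Pull back the universal cover $\C^q$ of the Albanese torus. This gives a $\Z^{2q}$-cover $\widetilde M\to M$ and a proper holomorphic map $\pi\colon\widetilde M\to\C^q$. By Lemma \ref{cover} it suffices to embed $F\times B$ in $\widetilde M$.

Choose linear coordinates on $\C^q$ whose standard form $\sigma$ is so small that $\omega'=\omega-\pi^*\sigma$ is K\"ahler. We may assume that $F$ lies over $0$. Since the fibre is general, $\pi(\widetilde M)$ is a $d$-dimensional submanifold near $0$ and $\pi$ is a submersion onto it along $F$.

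Fix $R>0$. For each $\lambda\ge1$ there is a K\"ahler form $\sigma_\lambda$ on $\C^q$ which equals $\lambda^2\sigma$ on $\{|\zeta|\le R/\lambda\}$ and differs from $\sigma$ by $dd^c$ of a compactly supported function. To see this, take a potential which is a function of $s=\log|\zeta|^2$. Let its derivative be strictly increasing, equal to $\lambda^2$ times that of the standard potential for $|\zeta|\le R/\lambda$, and equal to that of the standard potential for $|\zeta|\ge2R$. As $\pi$ is proper, Lemma \ref{moser} shows that $(\widetilde M,\omega)$ is symplectomorphic to $(\widetilde M,\omega'+\pi^*\sigma_\lambda)$.

Trivialize $\pi$ smoothly near $F$, over a chart $\zeta\in\C^d$ of its image which is unitary at $0$. Pull back $\omega'+\pi^*\sigma_\lambda$ by the map $(x,\zeta)\mapsto(x,\zeta/\lambda)$. As $\lambda\to\infty$, these forms converge in $C^\infty$ on $F\times\{|\zeta|\le R/2\}$ to the product of $\omega|_F$ with the standard form. They all restrict to $\omega|_F$ on $F\times\{0\}$, so they differ from the product form by exact forms whose primitives tend to zero. For large $\lambda$, Moser's argument embeds the product $F\times\{|\zeta|\le R/3\}$. Since $R$ is arbitrary, the proof is complete.
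\end{proof}

In particular, if the Albanese map of $M$ is generically finite, then $M\times\C$ contains balls of every size.

It remains to prove Theorem \ref{irregular}(ii). Since $b_1(M)>0$, we have $d\ge1$. If $d=2$, Proposition \ref{albanese} is the desired statement. If $d=1$, then $F$ has positive genus, because $M$ is not ruled. An infinite cyclic cover of $F$ contains discs of every area. So by Lemma \ref{cover}, for every disc $B\subset\C$,
$$B\times B\times\C\hookrightarrow F\times B\times\C\hookrightarrow M\times\C .$$
Hence $c_M(a)=0$ for all $a$. \qed

\end{document}
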